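\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\fa{\mathfrak a}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{Polynomial-time computation of the Dirichlet eigenvalues of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $k$th Dirichlet eigenvalue of the Laplacian on an arbitrary
polyhedron in three dimensions can be computed to $p$ binary digits in time
polynomial in $k$, $p$ and the bit length of the polyhedron. The algorithm is
deterministic. It requires no assumption on angles, aspect ratios, topology or
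spectral gaps. The difficulty is that an eigenfunction of a thin polyhedron can
concentrate in an exponentially short region far from every vertex. We first
construct a separated approximation of the eigenfunctions whose number of terms
is polylogarithmic in the aspect ratio and the accuracy. We then show that its
coefficient functions vary rapidly only near the zeros of a short list of
polynomials, which can be computed together with the eigenvalues. The same
result follows for polygons.
\end{abstract}

\section{Introduction}

The eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of the problem
\begin{equation}\label{evp}
-\Delta\phi=\lambda\phi\quad\text{in }\Omega,\qquad
\phi=0\quad\text{on }\partial\Omega
\end{equation}
determine the resonant frequencies of $\Omega$ and the rates at which heat
leaves it. We are concerned with the cost of computing $\lambda_k$ to $p$ digits
when the domain is part of the input. By a {\em polyhedron} we mean the interior
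of a finite union of closed nondegenerate tetrahedra in $\bbR^3$ with rational
vertices, and we write $B$ for the number of bits in its description. Such a
domain need not be convex, connected or Lipschitz. It may contain plates, tubes
and gaps whose thickness is exponentially small in $B$.

The numerical literature on \eqref{evp} is large. Finite element methods give
guaranteed two-sided bounds \cite{CG,LO}, and R\"osler and Stepanenko \cite{RS}
established computability of the spectrum for a wide class of rough domains.
Methods of fixed order, however, converge algebraically, so that their cost is
exponential in $p$. The method of particular solutions \cite{BT,FHM} has
produced more than a thousand digits for special polygons \cite{Jones}, as well
as certified enclosures \cite{DS}. The strongest general rates come from $hp$
methods, which converge exponentially on a {\em fixed} domain \cite{GB,SSW}
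because of the weighted analytic regularity established by Costabel, Dauge and
Nicaise \cite{CDN}. The constants in that theory depend on the domain.
Maz'ya and Shubin \cite{MS} gave estimates that are uniform over all domains,
but they determine $\lambda_1$ only up to a constant factor.

To our knowledge, it has remained open whether the cost can be polynomial in
$B$ and $p$ simultaneously, even for $\lambda_1$ on a convex polyhedron. There
are two obstacles.
\begin{enumerate}
\item The eigenfunctions of a thin domain concentrate where its cross-section
has the smallest eigenvalue \cite{BF,FS,Grieser}. This can happen at an
irrational position in the middle of a long edge, where a mesh graded toward the
corners and edges has no resolution.
\item There can be exponentially many eigenvalues below $2\lambda_1$, so that
methods relying on a spectral gap give no polynomial bound.
\end{enumerate}
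Asymptotic expansions describe particular families of thin domains. A general
polyhedron, however, can have many coupled plates and tubes at unrelated scales.

In this paper, we show that $\lambda_k$ can be computed with error at most
$2^{-p}$ in
\[ (B+k+p)^{O(1)} \]
bit operations. In suitable coordinates $(t,y,z)$, we approximate the first $k$
eigenfunctions by separated sums
\begin{equation}\label{sep}
\sum_{\alpha=1}^N u_\alpha(t)\,e_\alpha(y,z),
\end{equation}
where the $e_\alpha$ are known in advance and $N$ is polynomially bounded. This
leaves a system of ordinary differential equations with exponentially large
coefficients. For each length scale, we measure the residual of that system on a
moving window by a matrix which is polynomial in the position of the window.
Away from the zeros of an associated determinant, a solution that is smooth at
one scale is also smooth at the next. The determinants are formed directly from
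the equation, so the number of exceptional points grows additively from scale to
scale. This is the main new step.

Several ingredients are classical. The coordinates come from a cylindrical
decomposition \cite{Collins}, and the reduction \eqref{sep} is in the spirit of
\cite{VB}. We also use analytic deformation \cite{AC,Hunziker}, sinc
approximation in a strip \cite{Stenger}, and the localization formula and sum
rule of spectral theory \cite{CFKS,HS}.

Section \ref{prelim} contains the standard estimates that we need. The
approximation \eqref{sep} is constructed in Section \ref{secsep}, and its
dependence on $t$ is analyzed in Section \ref{secres}. The algorithm is given in
Section \ref{secalg}, followed by an example of the two obstacles in Section
\ref{secex}.

\section{Analytical preliminaries}\label{prelim}

The letters $C$ and $c$ denote positive absolute constants. A quantity is
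{\em polynomially bounded} if it is at most a fixed polynomial in $B$, $k$ and
$p$. We write $\fa(f,g)=\int\nabla f\cdot\nabla\bar g$ and $\fa(f)=\fa(f,f)$.
For real Lipschitz $\chi$, the product rule gives the localization formula
\begin{equation}\label{ims}
\fa(\chi f)=\Re\fa(f,\chi^2f)+\int|\nabla\chi|^2|f|^2 .
\end{equation}

We use the following facts about polynomials of degree $r$ on $[-1,1]$
\cite{BE,Trefethen}. Differentiation has norm at most $Cr^2$, both in $L^\infty$
and in $L^2$ (Markov's inequality). Interpolation at the $r+1$
Chebyshev--Lobatto points has norm at most $Cr$ in $L^\infty$, and converges
geometrically for functions holomorphic near $[-1,1]$. If a real function $u$ is
within $\eta$ of a polynomial of degree $r$ on an interval of any length, then
its interpolation error $e$ satisfies
\begin{equation}\label{interp}
|e|\le Cr\eta,\qquad |e'|^2\le Cr^6\eta\,\sup|u''| .
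\end{equation}
Indeed, $|e''|\le Cr^5\sup|u''|$ by Markov's inequality, and
$|e'|^2\le4\sup|e|\sup|e''|$ because $e'$ has a zero.

\begin{lemma}\label{analytic}
\emph{[Interior analyticity, \cite{MN}.]}
Consider a second order operator on the unit ball of $\bbR^3$ with ellipticity
constant at least $1/A$. Suppose that its real coefficients extend
holomorphically to the unit ball of $\bbC^3$, with modulus at most $A$. Then
every bounded solution $u$ of the homogeneous equation extends holomorphically
to the complex ball of radius $1/A'$ about the origin, with modulus at most
$A'\sup|u|$. Here $A'$ depends only on $A$.
\end{lemma}

The next lemma is a form of Bernstein's inequality for rational functions
(see \cite{BE}).

\begin{lemma}\label{rational}
Let $f$ be a matrix-valued rational function with $\|f\|\le1$ on $\bbR$, whose
poles lie among $z_1,\dots,z_D$, counted with multiplicity. If $t_0\in\bbR$ and
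all $|z_j-t_0|\ge\rho$, then $\|f(z)\|\le2$ for $|z-t_0|\le\rho/(4D)$.
\end{lemma}

\begin{proof}
By symmetry, assume $\Im z\ge0$. Multiply $f$ by the Blaschke product of its
poles in the upper half-plane and apply the maximum principle. Each factor
contributes at most
$|z-\bar z_j|/|z-z_j|\le1+2\Im z/|z-z_j|\le1+2/(3D)$.
\end{proof}

Finally, a function of low energy cannot oscillate rapidly.

\begin{lemma}\label{diam}
\emph{[Diamagnetic inequality, see \cite{LL}.]}
Let $O$ be bounded and open, let $\lambda\le\lambda_1(O)$, and let $X$ be a
bounded real vector field. Every complex $f\in H_0^1(O)$ satisfies
\[
\Big|\Im\int\bar f\,X\cdot\nabla f\Big|\le
\|X\|_\infty\|f\|\,\big(\fa(f)-\lambda\|f\|^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Where $f\ne0$, we have
$|\nabla f|^2=|\nabla|f||^2+|\Im(\bar f\nabla f)|^2/|f|^2$. The first term
integrates to at least $\lambda\|f\|^2$. Now apply the Cauchy--Schwarz
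inequality.
\end{proof}

\section{Separated approximation of the eigenfunctions}\label{secsep}

\subsection{Coordinates}

After a dyadic scaling, we may assume that $\Omega$ lies in the unit ball. Let
$n$ be the number of distinct planes containing faces of the tetrahedra, and set
$\gamma=4n^2$. We rotate $\Omega$ so that each plane is a graph over $(x_1,x_2)$,
each intersection line of two planes projects to a graph $x_2=g(x_1)$, and all
these graphs have slope at most $\gamma$. For this, at most $n^2$ unit vectors
must each have a component of size at least $1/\gamma$ along a specified axis. A
random rotation achieves $2/\gamma$ with probability at least $1/2$. A search
among the rotations given by integer quaternions of length at most $C\gamma$
therefore finds a rational one that works.

Let $\Theta_1\le\dots\le\Theta_n$ be the heights of the planes over
$(x_1,x_2)$. Let $\Xi_1\le\dots\le\Xi_m$ be the ordinates of the distinct
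projected lines over $x_1$. The abscissae at which two of these lines cross
divide $[-1,1]$ into intervals, called {\em slabs}. We define a continuous map
$F$ on $\mathcal R=[-1,1]\times[1,m]\times[1,n]$ as follows. For $y=j+\xi$ and
$z=i+\vartheta$ with $\xi,\vartheta\in[0,1]$,
\begin{align*}
x_1&=t,\\
x_2&=\Xi_j(t)+\xi a, & a&=\Xi_{j+1}(t)-\Xi_j(t),\\
x_3&=\Theta_i(t,x_2)+\vartheta b, & b&=\Theta_{i+1}(t,x_2)-\Theta_i(t,x_2).
\end{align*}
A {\em block} is the product of a slab and a unit square. On a block, $a=a(t)$
is affine and $b=b(t,y)$ is affine in each variable. Both are nonnegative, and
positive in the interior. The open blocks are mapped bijectively to disjoint
convex cells which meet none of the planes. Each cell is either contained in
$\Omega$ or disjoint from $\overline\Omega$, and in the latter case we call the
block {\em exterior}. Moreover, $\overline\Omega\subset F(\mathcal R)$.

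We identify a function on $\Omega$, extended by zero, with its pullback to
$\mathcal R$. On a block, $dx=ab\,dt\,dy\,dz$ and
\begin{equation}\label{grad}
\partial_1u=u_t-\sigma\frac{u_y}a-\sigma_1\frac{u_z}b,\qquad
\partial_2u=\frac{u_y}a-\sigma_2\frac{u_z}b,\qquad
\partial_3u=\frac{u_z}b,
\end{equation}
where $\sigma=(1-\xi)\Xi_j'+\xi\Xi_{j+1}'$ and
$\sigma_l=(1-\vartheta)\partial_l\Theta_i+\vartheta\partial_l\Theta_{i+1}$ are
bounded by $\gamma$. Hence $u_t=X\cdot\nabla u$ with $|X|\le C\gamma^2$, and
$\fa(u)$ is within a factor $C\gamma^4$ of
\[ \|u\|_E^2=\int\big(|u_t|^2+|u_y/a|^2+|u_z/b|^2\big)\,ab\,dt\,dy\,dz . \]

Let $\Lip(\Lambda)$ consist of the functions on $\mathcal R$ that vanish on
$\partial\mathcal R$ and on the exterior blocks, and that have Lipschitz
constants $\Lambda$, $\Lambda a$ and $\Lambda b$ along the $t$, $y$ and $z$
directions of every closed block. Such a function is constant on the fibers of
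$F$, since two points of a fiber are joined by a $y$-segment on which $a=0$ and
a $z$-segment on which $b=0$. By \eqref{grad}, these are therefore exactly the
Lipschitz functions on $\bbR^3$ that vanish off $\Omega$, and the two Lipschitz
constants agree up to a factor $C\gamma^2$.

We fix $G\ge2$, with $\log G$ polynomially bounded, which has the following
properties.
\begin{itemize}
\item It bounds $\gamma$, $k$, $\lambda_k$, the number of blocks, and the
maximum moduli of orthonormal eigenfunctions $\phi_1,\dots,\phi_k$.
\item The slab lengths, and the nonzero values of $a$ and $b$ at corners of
blocks, lie in $[1/G,G]$.
\item $\partial\Omega$ is a union of at most $G$ triangles of inradius at least
$1/G$.
\end{itemize}
This is possible because the data are rational, $\Omega$ contains a tetrahedron,
and $\|\phi_i\|_\infty\le C\lambda_i^{3/4}$ by comparison with the free heat
kernel. In the rest of this section, $\phi$ is one of $\phi_1,\dots,\phi_k$ and
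$\lambda$ is its eigenvalue.

\subsection{Analyticity in the transverse variables}

An eigenfunction of a thin plate oscillates across the plate. Along lines that
stay inside the plate, however, it is analytic at a scale independent of the
thickness.

\begin{lemma}\label{wedge}
Let $\mathcal W$ be $\bbR^3$, the open region between two parallel planes, or an
open convex wedge. Let $\mathcal B$ be an open ball of radius $k\rho$, centered
at $x\in\mathcal W$, which does not meet the edge of $\mathcal W$. Suppose that
$\mathcal B\cap\mathcal W\subset\Omega$ and
$\mathcal B\cap\partial\mathcal W\subset\partial\Omega$. If $|d|=1$ and
$x+\kappa d\in\mathcal W$ for $-\rho<\kappa<\rho$, then $\phi(x+\kappa d)$
extends holomorphically to $|\kappa|<c\rho$, with modulus at most
$C\|\phi\|_\infty$.
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. For a wedge of angle $\alpha$, use cylindrical
coordinates about its edge. Let $r$ and $\zeta$ be the radial and axial
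displacements from $x$, and let $\varpi\in(0,1)$ be the angle divided by
$\alpha$. The arc across the wedge has length $w(r)=w+\alpha r$, and
$\alpha\le w$ because $x$ is at distance at least one from the edge. For
parallel planes, use Cartesian coordinates and $\alpha=0$.

Suppose first that $w\ge1/10$ or $\mathcal W=\bbR^3$. Then
$\mathcal B\cap\mathcal W$ contains $k$ disjoint balls of radius $c$, so
$\lambda\le C$. Odd reflection extends $\phi$ to a solution of the Helmholtz
equation in the unit ball about $x$, bounded by $\|\phi\|_\infty$. The claim
follows from Lemma \ref{analytic}.

Now let $w<1/10$. For $r^2+\zeta^2<1/4$, write
$\phi=(w/w(r))^{1/2}\sum_{j\ge1}g_j(r,\zeta)\sin(j\pi\varpi)$. Then
$|g_j|\le C\|\phi\|_\infty$ and
\[ \Delta g_j=\Big(\frac{j^2\pi^2-\alpha^2/4}{w(r)^2}-\lambda\Big)g_j . \]
Multiply $\sin(\pi\varpi)$ by a bump supported in $1/4<r<1/3$, $|\zeta|<1/4$,
and take $k$ disjoint axial translates. The min-max principle gives
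$\lambda\le\pi^2/w(1/4)^2+C_1$, with $C_1$ absolute. Thus
\[
E_j:=\frac{j^2\pi^2}{w^2}-\lambda+C_1+1\ \ge\
1+\frac{(j^2-1)\pi^2}{w^2}+\frac{c\alpha}{w^3}.
\]
In particular, $j^2\alpha/w^3\le CE_j$. The function
$A_j(r)=1+j^2\pi^2(w(r)^{-2}-w^{-2})/E_j$ therefore satisfies $|A_j-1|\le1/2$
for complex $|r|\le c$. Introduce an extra variable $\tau$ and set
$\Gamma=g_j\cos(\sqrt{E_j}\,\tau)$. Then
\[
\Gamma_{rr}+\Gamma_{\zeta\zeta}+A_j\Gamma_{\tau\tau}
+\Big(C_1+1+\frac{\alpha^2}{4w(r)^2}\Big)\Gamma=0 .
\]
Lemma \ref{analytic} applies with constants independent of $j$. Evaluating at
$\tau=ic$ gives $|g_j|\le Ce^{-c(j-1)}\|\phi\|_\infty$ on a fixed complex
neighborhood of the origin. The series for $\phi$ is thus holomorphic and
bounded by $C\|\phi\|_\infty$ for $|r|,|\zeta|,|\Im\varpi|\le c$.

Finally, since the segment stays in $\mathcal W$, the angular component of $d$
is at most $Cw$. Along the line, $r$, $\zeta$ and $\varpi$ are therefore
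holomorphic for $|\kappa|\le c$, and they change by at most $C|\kappa|$.
\end{proof}

Consider the flow on $[0,1]$ given by
\[ \psi_s(\xi)=\frac{\xi e^s}{1-\xi+\xi e^s}, \]
which is translation by $s$ in the variable $\log(\xi/(1-\xi))$. Let $T_s^y$ and
$T_s^z$ denote composition with $\psi_s$ in $\xi$ and in $\vartheta$,
respectively, on all blocks at once. The quantities
\begin{equation}\label{ratios}
\psi_s'(\xi),\qquad\frac{\psi_s(\xi)}\xi,\qquad\frac{1-\psi_s(\xi)}{1-\xi}
\end{equation}
lie in $[e^{-|s|},e^{|s|}]$ for real $s$, and are $1+O(|s|)$ for small complex
$s$. The same holds for the factor by which $b$ changes, since $b$ is a
nonnegative combination of $\xi$ and $1-\xi$. Both groups therefore map
$\Lip(\Lambda)$ into $\Lip(e^{|s|}\Lambda)$, and act on $H_0^1(\Omega)$ with
norm at most $e^{|s|}$ with respect to $\|\cdot\|_E$.

\begin{lemma}\label{strip}
For either group, $s\mapsto T_s\phi$ extends holomorphically to the strip
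$|\Im s|<c/(k\gamma^6)$, with values in $H_0^1(\Omega)$ and
$\|T_s\phi\|_E\le G^Ce^{|\Re s|}$.
\end{lemma}

\begin{proof}
Let $x$ lie in a cell contained in $\Omega$, and let $s$ be small. The flow in
$z$ moves $x$ vertically by at most $C|s|\,b\min(\vartheta,1-\vartheta)$. The
ball of radius $cb\min(\vartheta,1-\vartheta)/\gamma$ about $x$ meets no plane,
so Lemma \ref{wedge} applies with $\mathcal W=\bbR^3$.

The flow in $y$ moves $x$ along a straight line by at most
$C\gamma|s|\,a\min(\xi,1-\xi)$. The disk of radius $ca\min(\xi,1-\xi)/\gamma$
about $(x_1,x_2)$ meets no projected line. Over this disk the planes do not
cross, so the component of $\Omega$ containing $x$ is the region between two of
them. Lemma \ref{wedge} applies with that wedge. In both cases, $(T_s\phi)(x)$
is holomorphic and bounded by $CG$ for $|s|\le c/(k\gamma^2)$. Hence $T_s\phi$
is holomorphic there with values in $L^2$.

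For real $s$, we have $\fa_s(T_s\phi,v)=\lambda\,\mathfrak m_s(T_s\phi,v)$ for
all $v\in H_0^1(\Omega)$, where $\fa_s(f,g)=\fa(T_{-s}f,T_{-s}g)$ and
$\mathfrak m_s(f,g)=(T_{-s}f,T_{-s}g)_{L^2}$. By \eqref{grad} and
\eqref{ratios}, these forms extend holomorphically to $|s|\le c$, with
$\mathfrak m_s$ bounded on $L^2$ and
\[ |\fa_s(f,g)-\fa(f,g)|\le C\gamma^2|s|\,\|f\|_E\|g\|_E . \]
Thus $\fa_s$ is coercive for $|s|\le c\gamma^{-6}$. Solving the equation by the
Lax--Milgram lemma gives a holomorphic extension with values in $H_0^1$ and norm
at most $G^C$ on the disk $|s|<c/(k\gamma^6)$. The group law extends it to the
strip.
\end{proof}

\subsection{Removal of the edge singularities}

\begin{lemma}\label{lipschitz}
For $0<\delta<c$, there is $\tilde\phi\in\Lip(G^C/\delta)$ with
$\|\phi-\tilde\phi\|_E\le G^C\delta^{1/7}$.
\end{lemma}

\begin{proof}
Let $\chi=\min\{1,(\dist(x,\Omega^c)/\delta-1)_+\}$ and $\tilde\phi=\chi\phi$.
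The Lipschitz bound follows from the interior gradient estimate. By \eqref{ims},
\[
\fa(\phi-\tilde\phi)\le(\delta^{-2}+\lambda)
\int_{\dist(x,\partial\Omega)<2\delta}\phi^2 .
\]
It suffices to estimate the integral near one triangle
$T\subset\partial\Omega$. Put $\rho=\delta^{2/3}$. Let $x_0\in T$ be the point
nearest to $x$, and let $\varrho$ be its distance from the boundary of $T$. The
points $x$ for which $x_0$ is within $\rho$ of the lines of two sides have
volume at most $G^C\rho^2\delta$. They contribute $G^C\delta^{7/3}$ to the
integral.

For any other $x$, let $\mathcal B$ be the ball of radius
$\rho_0=\max(\rho,\varrho)$ about $x_0$. Within $\mathcal B$, the triangle
coincides with a half-plane. Write it as $\{\zeta\le0\}$, where $\zeta$ is a
complex coordinate perpendicular to its edge. Let $x'$ and $\nu=\Im\zeta$ be the
tangential and normal displacements from $x_0$, and let
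$f=\Re\sqrt\zeta\ge0$. In $\mathcal B$, we have $|\nu|\le2\sqrt{2\rho_0}\,f$.
Consequently,
\[ w=|x'|^2-3\nu^2+12\rho_0^{3/2}f \]
satisfies $w\ge|x'|^2+\nu^2$, and $-\Delta w=2$ off the half-plane. The maximum
principle on $\mathcal B\cap\Omega$ gives $|\phi|\le G^2w/\rho_0^2$. At the
point $x$, we have $|x'|\le2\delta$ and $f^2\le C\delta^2/(\delta+\varrho)$.
Hence
\[ \phi(x)^2\le\frac{G^C\delta^2}{\rho\,(\delta+\varrho)} . \]
This integrates to at most $G^C\delta^{7/3}\log(1/\delta)$, and the lemma
follows.
\end{proof}

\subsection{The separated representation}

Let $h$ be a negative power of two and let $r$ be a positive integer. Divide
$[0,1]$ into the end intervals $[0,h]$ and $[1-h,1]$, the dyadic intervals
between $h$ and $1/2$, and their mirror images. Let $\mathbb S$ be the space of
continuous functions that are linear on the two end intervals and of degree at
most $r$ on the others. The {\em end layers} of a slab are its two end intervals
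of relative length $h$.

For each $t$, let $\mathcal N(t)$ consist of the continuous functions of $(y,z)$
that
\begin{itemize}
\item belong to $\mathbb S\otimes\mathbb S$ on each unit square,
\item vanish when $(t,y,z)$ lies on $\partial\mathcal R$ or in an exterior block,
\item are constant on $y$-segments where $a=0$ and on $z$-segments where $b=0$.
\end{itemize}
This space is defined by finitely many rational linear conditions, and does not
depend on $t$ inside a slab. Let $V$ be the space of functions $u$ that are
$H^1$ in $t$, linear in $t$ on the end layers, and satisfy
$u(t,\cdot)\in\mathcal N(t)$ for all $t$. On each slab, these have the form
\eqref{sep}.

Every piecewise polynomial element of $V$ belongs to some $\Lip(\Lambda)$. To
see this, note that $u_z$ and $b$ are both affine in $t$ on the end layers, and
both affine in $\xi$ on the end intervals. It thus suffices to check
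$|u_z|\le\Lambda b$ where each of $t$ and $\xi$ is either an endpoint or outside
these intervals. There, either $b=0$ and $u_z=0$, or $b\ge h^2/G$. The argument
for $u_y$ is the same. It follows that $V$ is a closed subspace of
$H_0^1(\Omega)$. We denote its Ritz values by $\mu_1\le\mu_2\le\cdots$.

\begin{theorem}\label{separated}
There are polynomially bounded choices of $r$ and $\log(1/h)$ for which
\[ \lambda_i\le\mu_i\le\lambda_i+2^{-p-1},\qquad i=1,\dots,k . \]
\end{theorem}

\begin{proof}
By the min-max principle, it suffices to approximate each $\phi$ by an element
of $V$ to within $C\epsilon$ in $\|\cdot\|_E$, where $\epsilon=2^{-p}G^{-C}$.
For each of the two groups, define
\[
S=\int_\bbR\kappa(s)\,T_s\,ds,\qquad
\kappa(s)=e^{-s^2}\,\frac{\sin Ws}{\pi s},\qquad W\ge1 .
\]
This operator has norm at most $CW$, both for $\|\cdot\|_E$ and for the
Lipschitz constant. By Lemma \ref{strip}, the Fourier transform of
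$e^{-s^2}T_s\phi$ is bounded by $G^Ce^{-c|\omega|/(k\gamma^6)}$. Fourier
inversion at $s=0$ then gives
\[ \|\phi-S\phi\|_E\le G^Ce^{-cW/(k\gamma^6)} . \]
We first choose $W$ so that $\|\phi-S^yS^z\phi\|_E\le\epsilon$. We then choose
$\delta$ in Lemma \ref{lipschitz} so that $v=S^yS^z\tilde\phi$ is within
$2\epsilon$ of $\phi$. We have $v\in\Lip(\Lambda)$ with
$\Lambda=G^CW^2/\delta$. Both $W$ and $\log\Lambda$ are polynomially bounded.

Let $\Pi^y$ and $\Pi^z$ be piecewise Chebyshev--Lobatto interpolation onto
$\mathbb S$, and let $\Pi^t$ be linear interpolation on the end layers. Each of
these maps $\Lip(\Lambda)$ into $\Lip(Cr^3\Lambda)$. In the direction of
interpolation, the weight $1$, $a$ or $b$ is constant, and Markov's inequality
applies. Differences in another direction commute with the interpolation, and
their weight is a nonnegative affine function of the interpolation variable.
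Such a bound is preserved on the end intervals, while on the other intervals the
weight varies by a factor of at most two. Thus $\Pi v=\Pi^t\Pi^y\Pi^zv$ lies in
$V\cap\Lip(Cr^9\Lambda)$. The region where some coordinate is in an end interval
therefore contributes at most $G^Cr^9\Lambda\sqrt h$ to $\|v-\Pi v\|_E$.

In the variables $\log(\xi/(1-\xi))$ and $\log(\vartheta/(1-\vartheta))$, the
function $v$ is the convolution of $\tilde\phi$ with $\kappa\otimes\kappa$.
Hence $v$ and $v_t$ are holomorphic in these variables, and bounded by
$G^C\Lambda e^{2W}$ when the imaginary parts are at most one. This domain
contains an ellipse of fixed shape about each dyadic interval. Since
$a,b\ge h^2/G$ on the remaining region, its contribution is at most
$G^C\Lambda h^{-C}e^{2W-cr}$. Take $r=C(W+\log(1/h))$. Both contributions are
then below $\epsilon$ once $\log(1/h)$ exceeds a fixed polynomial.
\end{proof}

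\section{Resolution in the remaining variable}\label{secres}

We divide each slab, without its end layers, into $O(\log(1/h))$ intervals
called {\em panels}. Each panel has length at most a quarter of its distance
from the ends of the slab. On a panel $I$, we fix a basis of $\mathcal N(t)$ and
identify $u\in V$ with its coefficient vector $u(t)\in\bbR^N$. By \eqref{grad},
the contributions of $I$ to $\|u\|^2$ and $\fa(u)$ have the form
\[
\int_I\langle Mu,u\rangle\,dt,\qquad
\int_I\langle Mu',u'\rangle+2\langle Qu,u'\rangle+\langle Ru,u\rangle\,dt .
\]
The matrix $M$ is a quadratic polynomial in $t$. We choose the basis rational,
and such that $M$ is diagonal with entries in $[1/2,2]$ at the midpoint $t_I$.
On the complex disk $|t-t_I|\le|I|$, both $a$ and $b$ change by a relative
amount of at most $1/4$. Hence $Q$, $R$ and $M^{-1}$ are holomorphic there, and
on $I$ we have
\[ \tfrac14\le M\le4,\qquad\|M'\|\le C/|I| . \]
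The Taylor coefficients of $Q$ and $R$ are integrals of rational functions of
$\xi$ whose denominators are powers of a linear function. They can be computed
to any precision in polynomial time.

Let $u_1,u_2,\dots$ be real orthonormal eigenfunctions of $\fa$ on $V$. On each
panel, they solve
\begin{equation}\label{ode}
\mathcal Au:=-(Mu'+Qu)'+Q^Tu'+Ru=\mu Mu .
\end{equation}
We fix a sufficiently large, polynomially bounded integer $\beta$ such that
\begin{itemize}
\item $N$, $p$, $k^2\gamma^2$ and the number of panels are at most $\beta$;
\item $\mu_k$, $1/|I|$, and the norms of $Q$ and $R$ on the disks are at most
$2^\beta$;
\item the coefficient vectors of $u_1,\dots,u_k$ are holomorphic and bounded by
$2^\beta$ within distance $2^{-\beta}$ of each panel.
\end{itemize}
The last property follows from the energy bound and \eqref{ode}, after
enlarging $\beta$ by a constant factor. Set $q=\beta^3$. We say that $u$ is
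{\em $\eta$-resolved} on an interval if it is uniformly within $\eta$ of a
polynomial of degree at most $q$ there.

The following theorem allows the scale of resolution to be increased.

\begin{theorem}\label{doubling}
There is a number $K$, with $16k^2\le K\le\beta^C$, for which the following
holds. Given a panel $I$ and rational numbers $\lambda$ and
$\ell\in[2^{-2\beta},1]$, one can compute in polynomial time a set
$Z(I,\ell,\lambda)\subset I$ of at most $\beta^C$ points, including the
endpoints of $I$, with this property. Let $u=u_i$, with $i\le k$ and
$|\lambda-\mu_i|\le\ell^{-2}$. Suppose that $t_0\in I$ is at distance at least
$2K\ell$ from $Z(I,\ell,\lambda)$, and that $u$ is $\eta$-resolved on
$[t-\ell,t+\ell]$ whenever $|t-t_0|\le K\ell$. Then $u$ is
$2^{C\beta}(\eta+2^{-q})$-resolved on $[t_0-32k^2\ell,\,t_0+32k^2\ell]$.
\end{theorem}

\begin{proof}
{\em Step 1: a residual that is polynomial in $t$.}
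We first remove the unknown eigenvalue from the equation. Put
$\theta=\ell^2(\mu_i-\lambda)/2$, so that $|\theta|\le1/2$, and let
\[ U=(u,\theta u,\dots,\theta^qu)\in\bbR^{N'},\qquad N'=N(q+1). \]
With $\mathsf J(g_0,\dots,g_q)=(g_1,\dots,g_q,0)$, define
$\mathcal D=\ell^2(\mathcal A-\lambda M)-2M\mathsf J$. By \eqref{ode}, only the
last component of $\mathcal DU$ is nonzero, and
$|\mathcal DU|\le2^{\beta+2-q}$.

We parametrize the window $[t-\ell,t+\ell]\subset I$ by $s\in[-1,1]$. Let
$\mathcal H=L^2((-1,1);\bbC^{N'})$, and let $\Pi_q$ be the orthogonal projection
onto the space $\mathcal H_q$ of polynomials of degree at most $q$. With
$\chi(s)=1-s^2$, define $E_t:\mathcal H\to\mathcal H_q$ by
\[
\langle E_tf,w\rangle=\langle f,\mathcal D^*(\chi^2w)\rangle,\qquad
w\in\mathcal H_q .
\]
Then $\|E_t\|\le2^{C\beta}$, and $E_tf=\Pi_q(\chi^2\mathcal Df)$ for smooth $f$.
Replace $Q$ and $R$ by approximations to their Taylor polynomials, with rational
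coefficients and degree $O(q)$. This gives an operator $\tilde E_t$ on
$\mathcal H_q$ which is polynomial in $t$ and within $2^{-q}$ of $E_t$ on every
such window. Using the transpose for the real $L^2$ pairing, set
\[
\mathcal P_t=(1+\tilde E_t^T\tilde E_t)^{-1}\Pi_q,\qquad
\Delta(t)=\det(1+\tilde E_t^T\tilde E_t).
\]
The polynomial $\Delta$ has rational coefficients and degree at most some
$D\le\beta^C$, and it is at least one on $\bbR$. We let $Z(I,\ell,\lambda)$
consist of the endpoints of $I$ and approximations, to within $\ell$, of those
real parts of zeros of $\Delta$ that lie in $I$. This is a polynomial-time
computation \cite{BPR}.

For real $t$, the spectral theorem gives $\|\mathcal P_t\|\le1$,
$\|\tilde E_t\mathcal P_t\|\le1$, and
$\|(1-\mathcal P_t)g\|\le\|\tilde E_tg\|$ for $g\in\mathcal H_q$. From now on we
use the variable $\tau=(t-t_0)/\ell$, and write $\mathcal C(\tau)=1-\mathcal P_t$.
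By hypothesis, $U(\tau+\cdot)$ is within $C\eta$ of its projection on
$\mathcal H_q$. Therefore
\begin{equation}\label{small}
\|\mathcal C(\tau)\,U(\tau+\cdot)\|\le2^{C\beta}(\eta+2^{-q}),
\qquad-K\le\tau\le K .
\end{equation}
No zero of $\Delta$ lies within $K\ell$ of $t_0$. By Lemma \ref{rational},
\begin{equation}\label{slow}
\mathcal C(\tau)\text{ is holomorphic and }\|\mathcal C(\tau)\|\le3
\quad\text{for }|\tau|\le K/(4D).
\end{equation}

{\em Step 2: rapid oscillations have a large residual.}
Consider the $k$ windows centered at $\tau=0,2,\dots,2k-2$. For at least one of
them, the part of $\Omega$ over the window has first eigenvalue at least
$\lambda_k$. Otherwise, there would be $k$ disjointly supported functions with
Rayleigh quotient below $\lambda_k$. Let $\tau_1$ be the center of such a
window, and let $E$ be its residual operator.

For $g\in\mathcal H_q$, the $q+1$ components of $\chi g$ define functions $f$
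supported in that part of $\Omega$. Since $\lambda\le\lambda_k+2\ell^{-2}$,
formula \eqref{ims} gives
\[
\ell\sum_f\big(\fa(f)-\lambda_k\|f\|^2\big)\le\Re\langle Eg,g\rangle+C\|g\|^2 .
\]
Apply Lemma \ref{diam} to each $f$, with $X\cdot\nabla=\partial_t$, and sum.
This yields
\begin{equation}\label{momentum}
\Big|\Im\int_{-1}^1\chi^2\langle Mg',g\rangle\,ds\Big|\le
C\gamma^2\|g\|\big(\|g\|^2+\|Eg\|\,\|g\|\big)^{1/2}.
\end{equation}

Let $e_\omega:\bbC^{N'}\to\mathcal H$ be the map $v\mapsto e^{i\omega s}v$. Take
$|v|=1$, put $g=(1-\mathcal C(\tau_1))e_\omega v$, and set
$\epsilon=\|g-e_\omega v\|$. Both $\|g\|$ and $\|Eg\|$ are at most $C$, so the
right side of \eqref{momentum} is at most $C\gamma^2$. On the left, replace the
second $g$ by $e_\omega v$. By Markov's inequality, this changes the integral by
$O(q^2\epsilon)$. Integration by parts then gives
\[
\int\chi^2\langle Mg',g\rangle\,ds
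=i\omega\Big(\int\chi^2\langle Mv,v\rangle\,ds+O(\epsilon)\Big)+O(1+q^2\epsilon).
\]
The last integral is at least $1/4$. Thus $\epsilon<cq^{-2}$ is impossible when
$|\omega|\ge\omega_0:=C\gamma^2$. In other words,
\begin{equation}\label{elliptic}
\|\mathcal C(\tau_1)e_\omega v\|\ge cq^{-2}|v|,\qquad|\omega|\ge\omega_0 .
\end{equation}

{\em Step 3: decay of the Fourier transform.}
With suitable absolute constants, let
\[
A=Cq^2\sqrt{N'},\qquad\rho=12A,\qquad K_1=20q\rho,\qquad K=Cq^2DK_1 .
\]
Fix $|\omega|\ge\omega_0$. By \eqref{elliptic}, $\mathcal C(\tau_1)e_\omega$ has
a left inverse $\mathcal L$ of norm at most $Cq^2$. By \eqref{slow} and Cauchy's
estimate, $\|\mathcal L\mathcal C(\tau)e_\omega-1\|\le1/2$ for complex
$|\tau|\le K_1$. On this disk, the operator
\[
\mathcal K(\tau)=(\mathcal L\mathcal C(\tau)e_\omega)^{-1}\mathcal L\mathcal C(\tau)
\]
is holomorphic, has norm at most $Cq^2$, and satisfies
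$\mathcal K(\tau)e_\omega=1$. Write
$\mathcal K(\tau)f=\int\kappa(\tau,s)e^{-i\omega s}f(s)\,ds$, and put
$\tilde U(\tau)=e^{-i\omega\tau}U(\tau)$. Then
$\|\kappa(\tau,\cdot)\|_{L^2}\le A$, and for real $\tau$,
\[
\int_{-1}^1\kappa(\tau,s)\,ds=1,\qquad
\Big|\int_{-1}^1\kappa(\tau,s)\,\tilde U(\tau+s)\,ds\Big|\le
\eta':=2^{C\beta}(\eta+2^{-q}).
\]
The second estimate follows from \eqref{small}. For a matrix-valued function
$\psi$ supported in $|\tau|\le K_1/2-1$, we obtain
\begin{equation}\label{transfer}
\Big|\int\psi\,\tilde U\,d\tau-\int(\mathcal T\psi)\,\tilde U\,d\tau\Big|
\le K_1\eta'\sup\|\psi\|,
\end{equation}
where
\[
(\mathcal T\psi)(\tau)=\int_{-1}^1
\big[\psi(\tau)\kappa(\tau,s)-\psi(\tau-s)\kappa(\tau-s,s)\big]\,ds .
\]

Let $\|\psi\|_j=\max_{l\le j}\rho^l\sup\|\psi^{(l)}\|$. For $|\tau|\le K_1/2$,
Cauchy's estimate gives
$\|\partial_\tau^l\kappa\|_{L^2(ds)}\le A\,l!\,(2/K_1)^l$. Leibniz's rule then
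gives $\|\partial_\tau^l(\psi\kappa)\|_{L^2(ds)}\le2A\rho^{-l}\|\psi\|_j$ for
$l\le j\le q$. Writing the difference in $\mathcal T$ as the integral of a
derivative, we find
\[
\|\mathcal T\psi\|_{j-1}\le\frac{6A}\rho\|\psi\|_j=\tfrac12\|\psi\|_j,
\qquad1\le j\le q .
\]

We now take a cutoff of Ehrenpreis type \cite{Hormander}. Let $\psi$ be the
indicator function of $|\tau|\le32k^2+q\rho$, convolved $q$ times with the
uniform probability density on $[-\rho,\rho]$. Then $\psi=1$ for
$|\tau|\le32k^2$, and $\|\psi\|_q\le1$. Each application of $\mathcal T$ widens
the support by at most one on each side, so \eqref{transfer} can be used $q$
times. Taking the first component of $U$ gives
\[
|\widehat{\psi u}(\omega)|\le2^{C\beta}(\eta+2^{-q}),\qquad|\omega|\ge\omega_0 .
\]

For very large frequencies, we use instead the analyticity of $u$ at scale
$2^{-\beta}$. After $q$ integrations by parts, it gives
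$|\widehat{\psi u}(\omega)|\le2^{C\beta}(Cq2^\beta/|\omega|)^q$. Combining the
two bounds,
\[
\int_{|\omega|\ge\omega_0}|\widehat{\psi u}(\omega)|\,d\omega
\le2^{C\beta}(\eta+2^{-q}).
\]
The part of $\psi u$ with $|\omega|\le\omega_0$ differs from its Taylor
polynomial of degree $q$ by at most
$2^{C\beta}(32k^2\omega_0)^{q+1}/(q+1)!$ on $|\tau|\le32k^2$. Since
$k^2\omega_0\le C\beta$, this is at most $2^{C\beta-q}$. The proof is complete.
\end{proof}

\begin{remark}
The zeros of $\Delta$ play the role of turning points. The proof does not
diagonalize \eqref{ode}, and it assumes no separation between transverse modes.
The exponentially large coefficients affect the errors only through the factor
$2^{C\beta}$, while $K$ remains polynomial.
\end{remark}

\section{Computation of the eigenvalues}\label{secalg}

Theorem \ref{doubling} requires an approximate eigenvalue at each scale. We
obtain it from the resolution achieved at the previous scale.

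\begin{theorem}\label{main}
There is a deterministic algorithm which, given a polyhedron
$\Omega\subset\bbR^3$ of bit length $B$ and positive integers $k$ and $p$,
computes $\lambda_1(\Omega),\dots,\lambda_k(\Omega)$ with error at most $2^{-p}$
in $(B+k+p)^{O(1)}$ bit operations.
\end{theorem}

\begin{proof}
By Theorem \ref{separated}, it suffices to compute $\mu_1,\dots,\mu_k$ to within
$2^{-p-1}$. We treat $i=1,\dots,k$ in turn. Throughout, we maintain a finite set
$Z$, which initially consists of the panel endpoints and only grows. Put
$d(t)=\dist(t,Z)$ and
\[
\ell_j=2^{j-2\beta},\qquad L_j=16k^2\ell_j,\qquad0\le j\le j_*,
\]
where $j_*\le2\beta$ is the first index with $K\ell_{j_*}>2$. For each $i$, we
establish the following statement for $j=0,\dots,j_*$ in succession.
\begin{quote}
$(\mathrm R_j)$ If $t$ lies in a panel $I$, and either $j=0$ or
$d(t)\ge K\ell_j$, then $u_i$ is $\eta_j$-resolved on $I\cap[t-L_j,t+L_j]$.
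\end{quote}
The statement remains true when $Z$ is enlarged. By Taylor's theorem,
$(\mathrm R_0)$ holds with $\eta_0=2^{\beta+1-q}$.

Suppose that $(\mathrm R_0),\dots,(\mathrm R_j)$ hold. We show below how to
compute a rational $\lambda$ with $|\lambda-\mu_i|\le\ell_j^{-2}$. We then add
the sets $Z(I,\ell_j,\lambda)$, for all panels $I$, to $Z$. Theorem
\ref{doubling} gives $(\mathrm R_{j+1})$ with
$\eta_{j+1}=2^{C\beta}(\eta_j+2^{-q})$. Since $q=\beta^3$, all the $\eta_j$ are
at most $2^{-q/2}$. Moreover, $Z$ never has more than $\beta^C$ points.

{\em The trial spaces.}
Consider the hat functions of half-width $L_j$ centered at the points of
$L_j\mathbb Z$. Call a hat {\em far} if its center $t$ lies in a panel and
$d(t)\ge K\ell_j$. Its support then lies in that panel, and $u_i$ is resolved on
the support. Let $\chi_*$ be one minus the sum of the far hats. This function
equals one on the end layers. It has $O(|Z|)$ kinks, because the far centers
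form at most $|Z|$ runs of consecutive grid points. Within the panels, it is
supported in $\{d\le2K\ell_j\}$.

Subdivide the panels into $O(K\beta|Z|)$ intervals $J$ such that
\[ |J|\le\max\big\{\ell_0,\ \min_Jd/K\big\}, \]
including the kinks of $\chi_*$ among the nodes. If $\min_Jd\le2K\ell_j$, then
$u_i$ is resolved on $J$. Indeed, let $j'\le j$ be the largest index with
$K\ell_{j'}\le\min_Jd$, or zero if there is none. Then $|J|\le2\ell_{j'}$, and
$(\mathrm R_{j'})$ applies. In the same way, $u_1,\dots,u_{i-1}$ are resolved on
every $J$, since all their scales have been completed.

Let $Y\subset V$ consist of the functions of degree at most $q+1$ in $t$ on each
$J$. If the hat of half-width $L_j$ centered at a real number $t$ is supported
in a panel, let $Y_t$ be the sum of $Y$ and the products of this hat with
$\bbR^N$-valued polynomials of degree at most $q$. For other $t$, let $Y_t=Y$.
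Define $\nu$ to be the infimum over $t$ of the $i$th Ritz value of $Y_t$. We
claim that
\begin{equation}\label{nu}
\mu_i\le\nu\le\mu_i+\tfrac14\ell_j^{-2}+2^{C\beta-q/4}.
\end{equation}

{\em Proof of \eqref{nu}.}
The lower bound holds because $Y_t\subset V$. For the upper bound, let $\chi$
range over the partition of unity formed by $\chi_*$ and the far hats. It has at
most $2^{2\beta+1}$ members, and
\[ \sum\chi^2\ge\tfrac12,\qquad\sum(\chi')^2\le2L_j^{-2}. \]
Each $\chi$ is constant on the end layers, so multiplication by $\chi$ preserves
$V$. Put $\chi_{lm}=\int\chi u_lu_m$. Formula \eqref{ims} gives the sum rule
\[ \sum_m(\mu_m-\mu_l)\chi_{lm}^2=\int(\chi')^2u_l^2 . \]
Sum this over $l\le i$, as in \cite{HS}. The terms with $m\le i$ cancel in
pairs, and all the others are nonnegative. Hence
$v_\chi=\chi u_i-\sum_{l<i}\chi_{il}u_l$ satisfies
\begin{equation}\label{numer}
0\le\fa(v_\chi)-\mu_i\|v_\chi\|^2=\sum_{m>i}(\mu_m-\mu_i)\chi_{im}^2
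\le\sum_{l\le i}\int(\chi')^2u_l^2 .
\end{equation}
The right side sums over $\chi$ to at most $2kL_j^{-2}$.

Let $w=\max_\chi\chi_{ii}$. We have $\|v_\chi\|\ge\chi_{ii}$,
$\chi_{il}^2\le\chi_{ii}\chi_{ll}$ and $\sum_\chi\chi_{ll}=1$. Therefore
\[
\sum_\chi\|v_\chi\|^2\ge\max\big\{w^2,\ \tfrac12-kw\big\}\ge\frac1{16k^2}.
\]
Discarding the terms with $\|v_\chi\|^2<2^{-3\beta}$ leaves at least half of
this lower bound. By \eqref{numer}, some remaining $v_\chi$ has Rayleigh
quotient at most
\[ \mu_i+64k^3L_j^{-2}\le\mu_i+\tfrac14\ell_j^{-2}. \]
The same bound holds on the span of $u_1,\dots,u_{i-1},v_\chi$, because these
functions are orthogonal in both forms. By \eqref{interp}, each of
$u_1,\dots,u_{i-1}$ and $\chi u_i$ is within $2^{C\beta-q/4}$, in
$H_0^1(\Omega)$, of an element of one and the same space $Y_t$. Since
$\|v_\chi\|^2\ge2^{-3\beta}$, replacing them by these approximations changes the
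largest Rayleigh quotient by at most $2^{C\beta-q/4}$. This proves \eqref{nu}.

{\em Computation of $\nu$.}
The $L^2$ form on $V$ has exact rational coefficients. We replace $\fa$ by a
form $\tilde\fa$ with rational, piecewise polynomial coefficients, such that
$|\tilde\fa(v)-\fa(v)|\le2^{-q}\fa(v)$ on $V$. On the panels, this is done by
Taylor expansion. On an end layer, the form is a finite matrix. Its entries are
computed by continuing the subdivision into panels and dropping a final interval
of exponentially small length. The dropped part is negligible, since the basis
functions are Lipschitz with constants whose logarithms are polynomially
bounded. The replacement changes $\nu$ by at most $2^{C\beta-q}$.

For a rational $\nu'$, the modified value of $\nu$ is below $\nu'$ exactly when,
for some $t$, the matrix of $\tilde\fa-\nu'\|\cdot\|^2$ on a spanning set of
$Y_t$ has at least $i$ negative eigenvalues. Its entries are polynomials in $t$
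between consecutive positions at which $t$ or $t\pm L_j$ meets a node. By
Descartes' rule, the number of negative eigenvalues is determined by the signs
of the coefficients of the characteristic polynomial. These coefficients are
univariate polynomials of polynomially bounded degree and bit length, so their
sign patterns can be listed in polynomial time \cite{BPR}. Bisection now yields
$\nu$ to within $2^{-p-2}$. By \eqref{nu}, the result $\lambda$ satisfies
$|\lambda-\mu_i|\le\ell_j^{-2}$, as required.

At $j=j_*$, the function $u_i$ is resolved on every $J$. The term
$\frac14\ell_j^{-2}$ can then be omitted from \eqref{nu}, and the computed value
is within $2^{-p-1}$ of $\mu_i$. There are at most $k(2\beta+1)$ stages. Each
set $Z(I,\ell,\lambda)$ depends on earlier stages only through the rounded
number $\lambda$, so all bit lengths remain polynomially bounded.
\end{proof}

\begin{corollary}
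The conclusion of Theorem \ref{main} holds in the plane, for the interior of any
finite union of nondegenerate rational triangles.
\end{corollary}

\begin{proof}
Choose a rational $\epsilon$ of polynomially bounded bit length with
$3\pi^2/\epsilon^2>\lambda_k(\Omega)$. Then
$\lambda_i(\Omega\times(0,\epsilon))=\lambda_i(\Omega)+\pi^2/\epsilon^2$ for
$i\le k$.
\end{proof}

\section{An example}\label{secex}

Both obstacles described in the introduction occur for the convex hexahedron
\[
\Omega_\epsilon=\{0<x_1<1,\ \ 0<x_2<\epsilon(1+x_1),\ \ 0<x_3<\epsilon(4-2x_1)\},
\]
whose bit length is $O(\log(1/\epsilon))$ when $\epsilon$ is a power of two. Its
cross-section at $x_1=t$ has first eigenvalue $\epsilon^{-2}v(t)$, where
\[ v(t)=\pi^2\big((1+t)^{-2}+(4-2t)^{-2}\big). \]
The function $v$ is strictly convex, with its minimum at
\[ t_*=\frac{4-2^{1/3}}{2+2^{1/3}}\approx0.84 . \]
Multiply the first eigenfunction of the cross-section by $k$ disjoint bumps of
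width $\sqrt{\epsilon/k}$ near $t_*$. For $k\le c/\epsilon$, this gives
\[
\epsilon^{-2}v(t_*)\le\lambda_1\le\lambda_k\le\epsilon^{-2}v(t_*)+Ck/\epsilon .
\]
There are thus at least $c/\epsilon$ eigenvalues below $2\lambda_1$. Next, apply
the eigenvalue bound on each cross-section to a normalized function $u$ with
$\fa(u)\le\lambda_1+1$. It gives
\[ \int(x_1-t_*)^2u^2\le C\epsilon . \]
Every accurate trial function must therefore concentrate within
$O(\sqrt\epsilon)$ of an irrational abscissa, at a fixed distance from all
vertices. This is the kind of location that the sets $Z(I,\ell,\lambda)$ must
detect.

\section{Conclusions}

The first $k$ Dirichlet eigenvalues of any polygon or polyhedron can be computed
in time polynomial in $k$, the size of the input and the number of digits. Two
of the three variables are discretized in advance. In the third, the points that
require refinement are found as zeros of determinants, one scale at a time. The
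result is a complexity bound: the exponents in our proof are large, and the
algorithm has not been implemented.

We have not treated Neumann conditions, or an index $k$ given in binary. The
restriction to three dimensions enters through Lemma \ref{wedge}, which leaves
only one direction in which concentration can occur away from the vertices. In
higher dimensions, the cross-sectional eigenvalue can depend nontrivially on
several variables, and the corresponding question remains open.

\end{document}
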